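\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{algo}{Algorithm}
\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\polylog}{polylog}

\title{Exact Optimal Transport in Nearly Quadratic Time\\ and Nearly Linear Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

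\begin{abstract}
This paper studies the time and working memory needed to solve a discrete
optimal transport (OT) problem with $N$ support points and a general cost
matrix. Scaling methods such as Bregman ADMM store only $O(N)$ numbers, but
their known complexity bounds are polynomial in the inverse accuracy or contain
unquantified constants. The fastest interior-point methods reach high accuracy
in nearly quadratic time, but they keep data for every matrix entry. We show
that both advantages can be obtained at once. We give a deterministic algorithm
that returns a feasible plan and a feasible dual solution with gap at most
$\eps$, using $N^2\polylog(N/\eps)$ operations and $N\polylog(N/\eps)$ memory.
For integer data it returns an exact primal--dual solution. For square
problems, these bounds match the size of the cost matrix and the size of the
answer up to logarithmic factors. The algorithm combines shortest-path
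computations on a sparse working set with an entropy test that decides which
rows and columns must be read again. It solves no linear system, and its
analysis is elementary. The logarithmic factors are large, so the contribution
is theoretical.
\end{abstract}

\section{Introduction}
\subsection{Optimal transport}
Let $a\in\R^m$ and $b\in\R^n$ be positive probability vectors with $m,n\ge2$,
and put $N=m+n$. The optimal transport (OT) problem and its dual are
\begin{equation}\label{eq:ot}
\min\{\ip CP\mid P\in\Pi\},\qquad
\max\{a^\top\alpha+b^\top\beta\mid \alpha_i+\beta_j\le C_{ij}\ \text{for all }i,j\},
\end{equation}
where $\Pi=\{P\ge0\mid Pe_n=a,\ P^\top e_m=b\}$. After a shift and a scaling,
we may assume that $C\in[0,1]^{m\times n}$. In large problems $C$ is often too
big to store, and an entry is recomputed from two data points whenever it is
needed. We therefore treat $C$ as read-only, charge one operation for reading
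an entry, and count all other storage as working memory.

Scaling methods suit this setting. A sweep of Sinkhorn's
algorithm~\cite{cuturi} takes $O(mn)$ operations and $O(N)$ memory. The same
holds for the Bregman ADMM (BADMM) of Hou and Toh~\cite{houtoh}, which targets
the unregularized problem. With unit multiplier stepsize, BADMM agrees with
Bregman Douglas--Rachford splitting~\cite{mxz} and with the one-sweep form of
IPOT~\cite{ipot}; see~\cite{chin,xuma} for this connection and for
implementations in linear memory. Hou and Toh prove linear convergence when the
penalty exceeds a data-dependent threshold, without quantifying the threshold
or the rate. Some restriction is needed, because the iteration can have
attracting cycles~\cite{lemley}. Methods based on area convexity do have a
uniform guarantee in linear memory, but they take $\tO(1/\eps)$
sweeps~\cite{jst,ajjst}. Sparse multiscale methods~\cite{schmitzer} also save
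memory, by exploiting the geometry of particular costs.

High accuracy in nearly quadratic time has been reached by a different route.
The randomized interior-point method of van den Brand et al.~\cite{vdb20} takes
$\tO(N^2)$ time, and the minimum-cost flow algorithms in~\cite{chen22,vdb23}
take $N^{2+o(1)}$ time, the latter deterministically. All three maintain
dynamic data structures on the full set of $mn$ arcs. Combinatorial algorithms
with comparable running times are known for unweighted matching~\cite{ck} and
maximum flow~\cite{bbst,bblst}, but these problems have no costs.
Table~\ref{tab:compare} summarizes the bounds. They leave a basic question
open: can general OT be solved to high accuracy in the memory of a scaling
method, and for the price of polylogarithmically many of its sweeps?

\begin{table}[ht]
\centering\small
\begin{tabular}{lllll}
\toprule
Method & Problem & Time & Memory & Deterministic\\
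\midrule
Area convexity~\cite{jst,ajjst} & OT & $\tO(n^2/\eps)$ & $\tO(n)$ & yes\\
Cost scaling~\cite{gt} & assignment & $\tO(n^{2.5})$ & $\tO(n)$ & yes\\
Interior point~\cite{vdb20} & OT & $\tO(n^2)$ & $\Omega(n^2)$ & no\\
Minimum-ratio cycles~\cite{vdb23} & OT & $n^{2+o(1)}$ & $\Omega(n^2)$ & yes\\
Theorem~\ref{thm:main} & OT & $\tO(n^2)$ & $\tO(n)$ & yes\\
\bottomrule
\end{tabular}
\caption{Bounds for general costs and $m=n$. Logarithmic factors in $n$, the
inverse accuracy and the size of the data are suppressed.}\label{tab:compare}
\end{table}

\subsection{Algorithmic framework}
We answer this question affirmatively with a column generation method. It runs
in rounds. A round with parameter $\mu$ either lowers the cost of the current
plan or proves that the plan is nearly optimal. It has three components.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item The working set consists of \emph{springs}. A spring is an arc with a
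flow and a quadratic penalty on changes in that flow. A spring of level
$\lambda$ carries about $2^\lambda\mu$ units. Canceling cycles ties the dual
slack of each spring to its flow. Thus a slack can move appreciably only if the
penalized objective decreases.
\item At each level, an \emph{averaging list} assigns a probability
distribution to every row and column. Inserting an arc mixes the distributions
at its ends. An arc is inserted only when the two distributions differ in the
entropy Bregman distance, so each insertion raises the total entropy. This
bounds the size of the working set.
\item When the two distributions are close, the row and the column are joined
by many short paths of springs. These paths control the slack of the entry
between them, although that entry is not stored. The lists spread the paths so
evenly that a change in one spring forces, on average, only a constant number
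of rows or columns to be read again.
\end{enumerate}
The main difficulty is that inserting springs changes the flow, which can
destroy other springs and call for more insertions. We choose the penalties so
that destroying a spring releases much more energy than the resulting
insertions consume.

Several ingredients come from earlier work. Averaging distributions along edges
is the mechanism of the cut-matching game~\cite{krv}, and its analysis by
entropy is due to Khandekar, Khot, Orecchia and Vishnoi~\cite{kkov}. Canceling
cycles under a penalized objective goes back to Wallacher and
Zimmermann~\cite{wz}. Charging the movement of the flow to the decrease of that
objective, so that stored approximations rarely change, is a device of Chen et
al.~\cite{chen22}. Our potential update is an out-of-kilter
step~\cite{fulkerson}. Well-connected subgraphs are used to detect changing
slacks in~\cite{vdb20}. Cutting-plane methods~\cite{av} show that $\tO(N)$
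generated constraints suffice, and Blikstad et al.~\cite{blikstad} use this for
the query complexity of matching. That argument does not bound the work of
finding each constraint, which can be a full sweep.

\subsection{Contributions}
The paper establishes the following results.
\begin{enumerate}[leftmargin=*]
\item We solve~\eqref{eq:ot} to gap $\eps$ with $N^2\polylog(N/\eps)$
operations and $N\polylog(N/\eps)$ memory. Both returned solutions are exactly
feasible. No assumption is made on the costs or the marginals. To our
knowledge, no earlier algorithm attains these two bounds together, even with
randomization.
\item We prove that the gap decreases linearly from the first round. It is
halved every $O(\log^2N)$ rounds, whatever the data.
\item For integer data, we obtain exact primal and dual solutions using numbers
of logarithmic length. In particular, the assignment problem has a
deterministic combinatorial algorithm with running time $\tO(n^2)$. To our
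knowledge this is new even with unlimited memory, where the best deterministic
bound was $n^{2+o(1)}$.
\end{enumerate}
The algorithm is not a variant of BADMM, and the results say nothing new about
the iterates of that method. It is sequential, and it reads rows and columns in
an adaptive order. We report no experiments.

\subsection{Organization}
Section~\ref{sec:algorithm} defines springs and averaging lists, states the
algorithm, and records the effect of each step. Section~\ref{sec:analysis}
proves the main theorem. Section~\ref{sec:implementation} supplies the
operation counts and precision bounds used in that proof, and
Section~\ref{sec:conclusion} concludes. Appendix~\ref{app:support} treats
support identification.

\subsection{Notation}
\textbf{Plans.} The vector $e_d\in\R^d$ has all entries one. A plan in $\Pi$ is
\emph{basic} if its bipartite support graph is a forest, so that it has at most
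$N-1$ positive entries. The \emph{gap} of a feasible primal--dual pair is
$\ip CP-a^\top\alpha-b^\top\beta$.

\smallskip\noindent\textbf{Entropy.} For positive probability vectors $y,z$,
we write $\Ent(y)=-\sum_ky_k\log y_k$ and $D_H(y;z)=\sum_ky_k\log(y_k/z_k)$.
Logarithms without a subscript are natural.

\smallskip\noindent\textbf{Complexity.} An operation is an arithmetic
operation, a comparison, a logarithm or a read of $C$. Memory is measured in
numbers. Section~\ref{sec:bits} shows that short numbers suffice.

\section{Column generation with averaging lists}\label{sec:algorithm}
Fix $\eps\in(0,1/2]$. Let $L=2+\log(N+1)$, let $h$ be the least power of two
with $h\ge1600L^2$, and set
\begin{equation}\label{eq:parameters}
K=64h,\qquad \delta=\frac1{16hK},\qquad Q=\frac2\delta,\qquad
\gamma=\frac1{32hQ}.
\end{equation}
Let $W\ge1$ be the least power of two such that
\begin{equation}\label{eq:W}
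W\ge h\Lambda N/\gamma,\qquad\text{where }\Lambda=\log_2(16KW/\eps).
\end{equation}
Then $h=O(\log^2N)$, $\Lambda=O(\log(N/\eps))$ and $W=O(h^4\Lambda N)$. The
parameter $\mu$ of a round is a power of two with
\begin{equation}\label{eq:mu}
\eps/(8KW)<\mu\le1/(8KW).
\end{equation}

\subsection{Springs and potentials}
Let $V$ be the disjoint union of the row and column indices, and add a vertex
$o$, the \emph{hub}. There is an arc $(i,j)$ of cost $C_{ij}$ from each row to
each column, and a \emph{hub arc} $(v,o)$ of cost zero for each $v\in V$. A
potential is a vector $\phi$ indexed by $V\cup\{o\}$. An arc $(u,v)$ of cost
$c$ has \emph{slack} $s_{uv}=c-\phi_u+\phi_v$. We put
$\cD(\phi)=\sum_ia_i\phi_i-\sum_jb_j\phi_j$.

\begin{definition}[Spring]\label{def:spring}
A spring $g$ lies on an arc and carries a flow $x_g$. We write $c_g$ and $s_g$
for the cost and slack of its arc. Several springs may lie on one arc. When $g$
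is created with flow $\bar x_g\ge0$, its \emph{level} $\lambda_g$ is fixed as
the largest integer with $2^{\lambda_g}\mu\le\max\{\bar x_g,\mu\}$. Its size,
scale and \emph{displacement} are
\[
\xi_g=2^{\lambda_g}\mu,\qquad \sigma_g=2^{-\lambda_g},\qquad
t_g=(x_g-\bar x_g)/\xi_g .
\]
It also has a \emph{label} $\hat t_g$, initially zero, which is a stored
earlier value of $t_g$.
\end{definition}
Thus $\xi_g\sigma_g=\mu$ and $0\le\bar x_g<2\xi_g$, and $\bar x_g\ge\xi_g$
whenever $\lambda_g\ge1$. Springs of level zero may carry negative flow. The
flow is \emph{conserved} if the net outflow is $a_i$ at row $i$, $-b_j$ at
column $j$, and zero at the hub. In that case
\begin{equation}\label{eq:duality}
\sum_gc_gx_g=\cD(\phi)+\sum_gs_gx_g\qquad\text{for every }\phi.
\end{equation}
The \emph{energy} is
\[
\Phi=\sum_g\Big(c_gx_g+\frac{K\mu}2t_g^2\Big).
\]
By~\eqref{eq:duality}, a change $\Delta x$ that preserves conservation changes
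the energy by
\begin{equation}\label{eq:change}
\Delta\Phi=\sum_g\Big[(s_g+K\sigma_gt_g)\Delta x_g+\frac{K\mu}2(\Delta t_g)^2\Big],
\qquad \sigma_g\Delta x_g=\mu\,\Delta t_g .
\end{equation}
Each spring defines two \emph{residual arcs}, one along its arc and one against
it, with respective lengths
\begin{equation}\label{eq:residual}
r_g^\pm=\pm(s_g+K\sigma_g\hat t_g)+2K\delta\sigma_g .
\end{equation}
The spring is \emph{balanced} if both lengths are nonnegative, that is, if
$|s_g+K\sigma_g\hat t_g|\le2K\delta\sigma_g$.

The next lemma turns low energy into a cheap plan. It is a sparse form of the
rounding in~\cite{awr}.
\begin{lemma}[Rounding]\label{lem:rounding}
Suppose that there are at most $W$ springs, the flow is conserved, and every
spring of positive level has nonnegative flow. Then a basic plan $P^+$ with
$\ip C{P^+}\le\Phi+W\mu$ can be found with $O(WN)$ operations and $O(W)$
memory.
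\end{lemma}
\begin{proof}
Put $Z=\mu\sum_{\lambda_g=0}|t_g|$. Hub springs will always be created with
zero flow, so they have level zero and $|x_g|=\mu|t_g|$. Any other spring with
negative flow has level zero and $|x_g|\le\mu|t_g|$. Let $X_{ij}$ be the sum of
the positive spring flows on $(i,j)$. Then
\[
\ip CX\le\sum_gc_gx_g+Z,\qquad \|Xe_n-a\|_1\le Z,\qquad \|X^\top e_m-b\|_1\le Z .
\]
Decrease entries to remove the excess in each row, and then in each column. The
missing mass is at most $2Z$. Fill it in by the northwest corner rule, which
adds at most $N$ entries. The resulting plan has cost at most
\[
\sum_gc_gx_g+3Z\le\Phi+\mu\sum_{\lambda_g=0}\Big(3|t_g|-\frac K2t_g^2\Big)
\le\Phi+\frac{9W\mu}{2K}\le\Phi+W\mu .
\]
Finally, insert its $O(W)$ positive entries into a forest one at a time. When a
cycle appears, shift mass around it, in a direction that does not raise the
cost, until an entry vanishes. Each insertion takes $O(N)$ operations.
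\end{proof}

\subsection{Averaging lists}
For each level $\lambda\ge1$ we keep a list $\cM_\lambda$, to which items are
only appended. An item is a \emph{gate} or a \emph{reset}. A gate is a spring
of level $\lambda$ between a row and a column. If that spring is later deleted,
the item stays in the list and is marked \emph{broken}. A reset names a vertex
of $V$. We omit the level from the notation when one list is considered.

\begin{definition}[Walks and ages]
The \emph{walk from $v\in V$} starts at $v$ and reads the list from the last
item to the first. At a gate, broken or not, that is incident with its current
position, it crosses to the other end with probability $\gamma$. At a reset of
its current position, it stops. It ignores all other items. Let $\pi_v$ be the
distribution of its final position, and let $p_v(g)$ be the probability that it
crosses $g$. Put
\[
\tilde\pi_v=\tfrac12\big(\pi_v+e_N/N\big),\qquad A_v=\sum_gp_v(g)w_g ,
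\]
where $w_g=1$ for a broken gate and $w_g=1/h$ otherwise. We call $A_v$ the
\emph{age} of $v$.
\end{definition}
The vectors $\pi_v$ are not all stored. They are determined by the list.

\begin{lemma}[Basic properties]\label{lem:walks}
The walks have the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item Every gate satisfies $p_v(g)\le\gamma$ and $\sum_vp_v(g)\le2\gamma$.
\item Appending an item changes only the walks from the vertices that it names.
\item Appending a gate between $u$ and $v$ replaces $\pi_u$ by
$(1-\gamma)\pi_u+\gamma\pi_v$, and symmetrically for $\pi_v$. It raises
$A_u+A_v$ by $2\gamma/h$. Appending a reset at $v$ makes $A_v=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start one walk at every vertex. The expected number of active walks at each
vertex is initially one. A gate replaces two of these numbers by averages of
them, and a reset replaces one by zero. Hence they never exceed one, which
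gives the second bound in~(i). The first holds because a walk meets each gate
at most once. Parts~(ii) and~(iii) follow by conditioning on the first item
read, which is the appended one.
\end{proof}

The next two lemmas treat the cases in which two distributions are far apart
and close together.

\begin{lemma}[Entropy gain]\label{lem:entropy}
Appending a gate between $u$ and $v$ raises
$\Ent(\tilde\pi_u)+\Ent(\tilde\pi_v)$ by at least
$\gamma D_H(\tilde\pi_u;\tilde\pi_v)/L$, where the distance is evaluated before
the gate is appended.
\end{lemma}
\begin{proof}
Write $y=\tilde\pi_u$, $z=\tilde\pi_v$, $\bar y=(y+z)/2$ and
$\theta_k=(y_k-z_k)/(y_k+z_k)$. The new vectors are
$(1-2\gamma)y+2\gamma\bar y$ and $(1-2\gamma)z+2\gamma\bar y$. By concavity,
the gain is at least
\begin{align*}
2\gamma\big[2\Ent(\bar y)-\Ent(y)-\Ent(z)\big]
&=2\gamma\sum_k\bar y_k\big[(1+\theta_k)\log(1+\theta_k)+(1-\theta_k)\log(1-\theta_k)\big]\\
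&\ge2\gamma\sum_k\bar y_k\theta_k^2=\gamma\sum_k\frac{(y_k-z_k)^2}{y_k+z_k}.
\end{align*}
All entries lie in $[1/(2N),(N+1)/(2N)]$, so
$\ell_k=|\log(y_k/z_k)|\le\log(N+1)$. Since $\ell\coth(\ell/2)\le2+\ell$,
\[
D_H(y;z)\le\sum_k(y_k-z_k)\log\frac{y_k}{z_k}
=\sum_{y_k\ne z_k}\frac{(y_k-z_k)^2}{y_k+z_k}\,\ell_k\coth\frac{\ell_k}2
\le L\sum_k\frac{(y_k-z_k)^2}{y_k+z_k}.\qedhere
\]
\end{proof}

\begin{lemma}[Short paths]\label{lem:paths}
Let $u\ne v$, and let $F$ be a set of gates. Suppose that each of
\[
D_H(\tilde\pi_u;\tilde\pi_v),\quad A_u,\quad A_v,\quad
\sum_{g\in F}p_u(g),\quad \sum_{g\in F}p_v(g)
\]
is at most $1/10$. Then $u$ and $v$ are joined by a path of at most $2h$
unbroken gates outside $F$. The gates may be traversed in either direction.
\end{lemma}
\begin{proof}
Pinsker's inequality gives
\[
\sum_k\min\{\pi_u(k),\pi_v(k)\}=1-\|\tilde\pi_u-\tilde\pi_v\|_1\ge1-\sqrt{1/5}>\tfrac12 .
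\]
Call a walk good if it crosses no gate of $F$ and the weights $w_g$ of the
gates it crosses sum to less than one. A good walk crosses fewer than $h$
gates, all unbroken. By Markov's inequality, each of the two walks fails to be
good with probability at most $1/5$. Removing these outcomes lowers the
displayed overlap by at most $2/5$. Hence some vertex is the final position of
a good walk from $u$ and of a good walk from $v$. Their union contains the
required path.
\end{proof}

\subsection{The algorithm}
To allow for rounding errors, comparisons involving the walks have a margin. A
\emph{test} of a number $z$ answers ``small'' or ``large''. It may answer small
only if $z\le1/10$, and large only if $z\ge1/20$. For an empty list and
$u\ne v$, the distance $D_H(\tilde\pi_u;\tilde\pi_v)$ is at least $1/2$ by
Pinsker's inequality, so it tests large.

Each $v\in V$ has a counter $\omega_v$, which measures the changes relevant to
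$v$ since its entries were last checked. To \emph{report} a spring $g$ means
the following. If $g$ is a gate, add $p_v(g)$ to $\omega_v$ for every $v$. If
$g$ lies on the hub arc at $v$, add one to $\omega_v$. Otherwise do nothing.

\begin{algo}[One round]\label{alg:round}
The input is a basic plan $P$ and a parameter $\mu$. Create one spring with
flow $P_{ij}$ for each positive entry of $P$, and $Q$ springs with zero flow on
each hub arc. Start with $\phi=0$, empty lists, and $\omega_v=1$ for all $v$.
In each iteration, execute the \emph{first} of the following steps that
applies.
\begin{enumerate}[label=\textbf{S\arabic*.},ref=S\arabic*,leftmargin=*]
\item\label{s:improve} (Improvement.) If $\Phi\le\ip CP-2W\mu$, return the plan
$P^+$ of Lemma~\ref{lem:rounding}.
\item\label{s:break} (Break.) If some spring has $\lambda_g\ge1$ and
$t_g\le-1/2$, report it, delete it, and create a spring with the same arc and
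flow. The new spring is not a gate.
\item\label{s:relabel} (Relabel.) If some spring has $|t_g-\hat t_g|\ge\delta$,
report it and set $\hat t_g=t_g$.
\item\label{s:balance} (Balance.) If some residual arc, from $u$ to $v$, has
length $r<0$, compute the distances $d(\cdot)$ from $v$ with every residual
length replaced by its positive part.
\begin{enumerate}[label=(\alph*)]
\item If $d(u)+r\ge0$, replace $\phi$ by $\phi-d+d(o)$.
\item Otherwise, this arc and a shortest path from $v$ to $u$ form a cycle.
Send $\delta\min_g\xi_g$ units around it, the minimum being over the springs of
the cycle.
\end{enumerate}
\item\label{s:reset} (Reset.) If some age $A_v^\lambda$ tests large, append a
reset at $v$ to $\cM_\lambda$ and add one to $\omega_v$.
\item\label{s:scan} (Scan.) If some $\omega_v$ tests large, read row or column
$v$ of $C$. For each of its entries $(i,j)$, with other end $u$, let
$\lambda_{ij}$ be the largest $\lambda\ge1$ for which
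$D_H(\tilde\pi_u^\lambda;\tilde\pi_v^\lambda)$ tests small, or zero if there is
none.
\begin{enumerate}[label=(\alph*)]
\item If $s_{ij}\ge2^{-\lambda_{ij}}$ for all these entries, set $\omega_v=0$.
\item Otherwise, choose an entry with $s_{ij}<2^{-\lambda}$, where
$\lambda=\lambda_{ij}$. Find $Q$ paths from $j$ to $i$ that share no spring and
have at most $2h$ springs each. Use unbroken gates of $\cM_\lambda$ if
$\lambda\ge1$, and hub springs if $\lambda=0$. Send $2^{\lambda+1}\mu/Q$ units
along each path. Create a spring on $(i,j)$ with flow $2^{\lambda+1}\mu$,
append it to $\cM_{\lambda+1}$ as a gate, and add one to $\omega_i$ and
$\omega_j$.
\end{enumerate}
\item\label{s:certify} (Certificate.) Return $\alpha_i=\phi_i$ and
$\beta_j=-\phi_j$.
\end{enumerate}
\end{algo}

\begin{algo}[Outer loop]\label{alg:outer}
Start with the northwest corner plan $P$, the dual solution
$(\alpha,\beta)=(0,0)$, and $\tau=1$. While $\tau>\eps$, run
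Algorithm~\ref{alg:round} on $P$ with $\mu=\tau/(8KW)$. If it returns a plan,
replace $P$ by that plan. If it returns a dual solution, replace
$(\alpha,\beta)$ by it and halve $\tau$.
\end{algo}

\subsection{Properties of the iterates}
Hub springs are never deleted. Hence the residual graph is strongly connected,
and the distances in~\ref{s:balance} are finite. We call~\ref{s:balance}(b) a
\emph{cycle push} and~\ref{s:scan}(b) an \emph{insertion}. By the order of the
steps, in~\ref{s:scan} and~\ref{s:certify} every age is at most $1/10$, every
spring is balanced, and $|t_g-\hat t_g|<\delta$. In particular, in those two
steps,
\begin{equation}\label{eq:equilibrium}
|s_g+K\sigma_gt_g|\le3K\delta\sigma_g\qquad\text{for every spring }g.
\end{equation}

\begin{proposition}[Effect of the steps]\label{prop:steps}
Algorithm~\ref{alg:round} has the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=*]
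\item The paths in an insertion exist and can be found by $Q$ breadth-first
searches.
\item The flow is always conserved, and springs of positive level always have
positive flow.
\item A break lowers $\Phi$ by at least $K\mu/8$.
\item A cycle push has $\sum_g|\Delta t_g|\ge\delta$ and lowers $\Phi$ by at
least $\frac\mu{32h}\sum_g|\Delta t_g|$.
\item An insertion has $\sum_g|\Delta t_g|\le4h$ and raises $\Phi$ by at most
$3\mu$.
\item In~\ref{s:balance}(a), every residual length $r'$ is replaced by a number
that is at least $\min\{r',0\}$, and the number of negative residual arcs
decreases.
\end{enumerate}
Only the steps in \textup{(iii)--(v)} change $\Phi$.
\end{proposition}
\begin{proof}
(i) For $\lambda=0$, use the $Q$ springs on each of the two hub arcs. For
$\lambda\ge1$, choose the paths one after another, and let $F$ be the set of
gates already used. Then $|F|\le2hQ$, so Lemma~\ref{lem:walks}(i) gives
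$\sum_{g\in F}p_v(g)\le2hQ\gamma=1/16$ for every $v$. Lemma~\ref{lem:paths}
supplies another path.

(ii) Cycle pushes and insertions send flow around cycles, so they preserve
conservation. In an insertion, every spring on a path has
$|\Delta t_g|=2/Q=\delta$. The cycle in~\ref{s:balance}(b) is simple and has
negative length. It is not formed by the two residual arcs of one spring,
because $r_g^++r_g^->0$. Thus it uses each spring at most once, and
$|\Delta t_g|\le\delta$, with equality for a spring of least size. Before
either step, \ref{s:break} does not apply. Hence every spring of positive level
has $t_g>-1/2-\delta$ afterwards, and $x_g\ge\xi_g(1+t_g)>0$.

(iii) The new spring has the same flow and zero displacement, whereas the old
one had $t_g^2\ge1/4$.

(iv) The first claim was shown in~(ii). Since the cycle has negative length and
$|t_g-\hat t_g|<\delta$, equation~\eqref{eq:residual} gives
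\[
\sum_g\pm(s_g+K\sigma_gt_g)<-K\delta\sum_g\sigma_g ,
\]
where the sums run over the cycle and the signs follow its orientation.
Substituting into~\eqref{eq:change} and using $|\Delta t_g|\le\delta$, we
obtain
\[
\Delta\Phi\le-K\delta\mu\sum_g|\Delta t_g|+\frac{K\delta\mu}2\sum_g|\Delta t_g|
=-\frac\mu{32h}\sum_g|\Delta t_g| .
\]

(v) At most $2hQ$ springs move, each by $\delta$, and $2hQ\delta=4h$. The new
spring has zero displacement, so by~\eqref{eq:duality} it contributes
$s_{ij}2^{\lambda+1}\mu<2\mu$ to the change in energy. Equations
\eqref{eq:change} and~\eqref{eq:equilibrium} bound the other contributions.
Together they give
\[
\Delta\Phi\le2\mu+4h\mu\big(3K\delta+\tfrac12K\delta\big)=2\mu+\tfrac{14}{16}\mu\le3\mu .
\]

(vi) A residual arc from $u'$ to $v'$ of length $r'$ receives the length
$r'+d(u')-d(v')$. This is at least $\min\{r',0\}$, since
$d(v')\le d(u')+\max\{r',0\}$. The chosen arc receives the length
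$r+d(u)\ge0$.
\end{proof}

\section{Convergence analysis}\label{sec:analysis}

\begin{theorem}[Optimal transport in nearly linear memory]\label{thm:main}
For every $C\in[0,1]^{m\times n}$, all marginals $a,b$ and every
$\eps\in(0,1/2]$, the deterministic Algorithm~\ref{alg:outer} has the following
properties.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item \textup{(Linear convergence.)} After $k$ rounds, $P$ is a basic plan,
$(\alpha,\beta)$ is dual feasible, and
\[
\ip CP-a^\top\alpha-b^\top\beta\le2^{-\lfloor k/(8K+1)\rfloor},\qquad K=O(\log^2N).
\]
The algorithm stops with gap at most $\eps$ after $O(\log^2N\log(1/\eps))$
rounds.
\item \textup{(Time and memory.)} It uses
\[
O\big(N^2\log^{24}N\,\log^3(N/\eps)\big)\ \text{operations and}\quad
O\big(N\log^8N\,\log(N/\eps)\big)\ \text{memory}.
\]
\item \textup{(Exact solution.)} Suppose instead that the marginals are
positive integer vectors with common sum $U$, and that the costs are integers
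in $[0,M]$, where $M\ge1$. Then integer optimal solutions of both problems
in~\eqref{eq:ot} can be computed deterministically with $N^2\polylog(NUM)$ bit
operations and $N\polylog(NUM)$ bits of working memory.
\end{enumerate}
\end{theorem}

\begin{remark}[Optimality]
For $m=n$, the time bound is optimal up to logarithmic factors. Take uniform
marginals and the cost matrix of all ones, and suppose that a deterministic
algorithm reads fewer than $n^2/2$ entries. One of the $n$ cyclic diagonals
then contains more than $n/2$ unread entries. Setting them to zero lowers the
optimal value from one to less than $1/2$, without changing the output. So the
algorithm cannot return a gap of at most $1/2$ on both instances. The memory
bound matches the size of the output up to logarithmic factors.
\end{remark}

The proof has three stages. We bound the working set, then show that the
returned potential is feasible for all $mn$ constraints, and finally count the
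iterations. Throughout, we consider one round. At the start of an iteration,
let $G$, $B$ and $R$ be the numbers of insertions, breaks and resets performed
so far. Let $\cV$ be the sum of $\sum_g|\Delta t_g|$ over the cycle pushes
performed so far.

\subsection{Size of the working set}
We first count insertions in terms of breaks.

\begin{lemma}[Entropy count]\label{lem:count}
If at most $\Lambda$ lists are nonempty, then
\begin{equation}\label{eq:count}
R\le40\gamma(G/h+B),\qquad G\le W/40+hB .
\end{equation}
\end{lemma}
\begin{proof}
The sum of all ages, over all levels, starts at zero and stays nonnegative. By
Lemma~\ref{lem:walks}, an insertion raises it by $2\gamma/h$ and a break raises
it by at most $2\gamma$. A reset lowers it by at least $1/20$. This proves the
first inequality.

For each nonempty list, $\sum_v\Ent(\tilde\pi_v)$ lies in $[0,NL]$. A break
leaves this sum unchanged, and a reset lowers it by at most $L$. A gate is
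appended at level $\lambda_{ij}+1$, where the distance tested large by the
maximality of $\lambda_{ij}$. By Lemma~\ref{lem:entropy}, the gate raises the
sum by at least $\gamma/(20L)$. Adding over the lists gives
$G\gamma/(20L)\le L(\Lambda N+R)$. Since $800L^2\le h/2$,
\[
G\le\frac{20L^2\Lambda N}\gamma+800L^2\Big(\frac Gh+B\Big)
\le\frac{h\Lambda N}{80\gamma}+\frac G2+\frac{hB}2 .
\]
The second inequality now follows from~\eqref{eq:W}.
\end{proof}

The energy gives an inequality in the opposite direction, and the two together
bound the working set.

\begin{proposition}[Bounded working set]\label{prop:size}
At the start of every iteration, $G\le W/2$, there are at most $W$ springs, all
levels are at most $\Lambda$, and
\begin{equation}\label{eq:displacement}
\sum_gt_g^2\le12/(K\mu).
\end{equation}
If the iteration does not execute~\ref{s:improve}, then also $B\le W$,
$R\le W$ and $\cV\le112hW$.
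\end{proposition}
\begin{proof}
We use induction on the iterations. Initially there are at most
$(Q+1)N\le W/2$ springs. Their displacements are zero, and their flows are at
most one, so their levels are at most $\log_2(1/\mu)\le\Lambda$.

(i) Suppose that the first four claims hold at the start of an iteration that
does not execute~\ref{s:improve}. Then $\Phi>\ip CP-2W\mu$. The initial energy
is $\ip CP$, so Proposition~\ref{prop:steps} gives
\begin{equation}\label{eq:budget}
8hB+\frac{\cV}{32h}\le3G+2W .
\end{equation}
Combining this with~\eqref{eq:count} yields $G\le W/40+3G/8+W/4$, that is,
$G\le0.44\,W$. The bounds on $B$ and $\cV$ follow from~\eqref{eq:budget}, and
the bound on $R$ then follows from~\eqref{eq:count}. The iteration makes at
most one insertion, and a break does not change the number of springs. So
afterwards $G\le W/2$ and there are at most $W$ springs.

(ii) It remains to bound the displacements and levels after the iteration. By
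Proposition~\ref{prop:steps} and~\eqref{eq:mu}, $\Phi\le1+3W\mu\le2$. Only
springs of level zero can have negative flow, so $c_gx_g\ge-\mu|t_g|$ for every
$g$. Using $Kt^2/4-|t|\ge-1/K$, we obtain
\[
2\ge\Phi\ge\frac{K\mu}4\sum_gt_g^2-\frac{W\mu}K .
\]
This implies~\eqref{eq:displacement}. By the Cauchy--Schwarz inequality, the
negative flows sum in absolute value to at most
$\mu\sum_g|t_g|\le\sqrt{12W\mu/K}<1$. Conservation at row $i$ then shows that
every spring on an arc $(i,j)$ has flow less than two. A spring created in this
iteration therefore has level less than $\log_2(2/\mu)$, which is at most
$\Lambda$ by~\eqref{eq:W} and~\eqref{eq:mu}.
\end{proof}

\subsection{Dual feasibility and the duality gap}
When the round returns a potential, most entries were last read under a
different potential. The next lemma shows that their slacks are still positive.

\begin{lemma}[Dual feasibility]\label{lem:feasible}
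If the round ends in~\ref{s:certify}, then $s_{ij}>0$ for all $i,j$.
\end{lemma}
\begin{proof}
Fix $(i,j)$. At the end, $\omega_i,\omega_j\le1/10$. Both counters start at one
and decrease only in~\ref{s:scan}(a). Let $k$ be the last iteration in which
either of them was set to zero. In that iteration, $s_{ij}\ge2^{-\lambda}$ with
$\lambda=\lambda_{ij}$. The amount added to each of the two counters after
iteration $k$ is at most $1/10$. Consequently, after iteration $k$, no list
item naming $i$ or $j$ is appended, and no hub spring at $i$ or $j$ is
relabeled.

We claim that $i$ and $j$ are joined by a path of at most $2h$ springs of level
$\lambda$ that exist, with unchanged labels, from iteration $k$ to the end. For
$\lambda=0$, take two hub springs. For $\lambda\ge1$, let $F$ be the set of
gates that are in $\cM_\lambda$ at iteration $k$ and are later broken or
relabeled. By Lemma~\ref{lem:walks}(ii), the probabilities $p_i(g)$ and
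$p_j(g)$ do not change after iteration $k$. Every gate of $F$ is reported at
least once in that period. Hence
\[
\sum_{g\in F}p_i(g)\le\tfrac1{10},\qquad \sum_{g\in F}p_j(g)\le\tfrac1{10}.
\]
At iteration $k$, the ages are at most $1/10$, and the distance between the two
distributions tests small. Lemma~\ref{lem:paths}, applied to the list at that
iteration, proves the claim.

Each spring on the path is balanced at iteration $k$ and at the end, with the
same label. So its slack at these two times differs by at most
$4K\delta2^{-\lambda}$. The change in $\phi_i-\phi_j$ is a signed sum of these
differences. Therefore the final slack satisfies
\[
s_{ij}\ge2^{-\lambda}-8hK\delta\,2^{-\lambda}=2^{-\lambda-1}>0 .\qedhere
\]
\end{proof}

\begin{proposition}[Outcome of a round]\label{prop:outcome}
If the round ends in~\ref{s:improve}, it returns a basic plan with
$\ip C{P^+}\le\ip CP-W\mu$. If it ends in~\ref{s:certify}, it returns a dual
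feasible $(\alpha,\beta)$ whose gap with the input plan $P$ is at most
$4KW\mu$.
\end{proposition}
\begin{proof}
The first statement follows from Lemma~\ref{lem:rounding}, whose hypotheses
hold by Propositions~\ref{prop:steps} and~\ref{prop:size}.

For the second, Lemma~\ref{lem:feasible} gives dual feasibility. Write
$x_g=\xi_g(y_g+t_g)$ with $0\le y_g<2$. By~\eqref{eq:equilibrium},
$s_g=\sigma_g(\theta_g-Kt_g)$ with $|\theta_g|\le1$. Thus
\[
s_gx_g+\frac{K\mu}2t_g^2
\le\mu\Big(-\frac K2t_g^2+(2K+1)|t_g|+2\Big)
\le\mu\Big(\frac{(2K+1)^2}{2K}+2\Big)\le3K\mu .
\]
Summing over the springs and using~\eqref{eq:duality} gives
$\Phi\le\cD(\phi)+3KW\mu$. Since~\ref{s:improve} does not apply,
$\ip CP<\Phi+2W\mu\le\cD(\phi)+4KW\mu$.
\end{proof}

\subsection{Iteration count and linear convergence}

\begin{proposition}[Length of a round]\label{prop:length}
A round ends after $O(h^3W)$ iterations.
\end{proposition}
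\begin{proof}
Consider the start of any iteration that does not execute~\ref{s:improve}. We
count the preceding iterations by type. By Proposition~\ref{prop:size}, the
numbers of insertions, breaks and resets are at most $W$ each. By
Proposition~\ref{prop:steps}(iv), there have been at most $\cV/\delta$ cycle
pushes.

Let $E$ be the number of relabels. A spring is relabeled only when its
displacement has moved by at least $\delta$ since its creation or its previous
relabel. Proposition~\ref{prop:steps}(v) therefore gives
\[
E\le(\cV+4hG)/\delta\le114hW/\delta .
\]

Residual lengths depend on the labels and on $\phi$, but not on the current
flows. By Proposition~\ref{prop:steps}(vi), a residual arc can become negative
only when its spring is created or relabeled, and each execution
of~\ref{s:balance}(a) removes a negative arc. At most $W+B$ springs have been
created. So there have been at most $2(W+B+E)$ such executions.

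Finally, $\sum_v\omega_v$ starts at $N$ and stays nonnegative. An insertion
raises it by two and a reset by one. A report raises it by at most one, by
Lemma~\ref{lem:walks}(i). Each execution of~\ref{s:scan}(a) lowers it by at
least $1/20$. So there have been at most $20(N+2G+R+B+E)$ such executions.
Since $1/\delta=O(h^2)$, the total is $O(h^3W)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
(i) The initial pair is feasible and has gap at most one. While $\tau>\eps$,
the parameter $\mu=\tau/(8KW)$ satisfies~\eqref{eq:mu}. Suppose that the
current pair is feasible and has gap at most $\tau$. The round terminates by
Proposition~\ref{prop:length}. By Proposition~\ref{prop:outcome}, it either
lowers the cost by at least $\tau/(8K)$ or produces a feasible pair with gap at
most $\tau/2$. The gap is nonnegative, so the first outcome occurs at most $8K$
times for each value of $\tau$. This proves~(i).

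(ii) By Proposition~\ref{prop:cost} below, a round takes $O(h^3W^2)$ operations
and $O(W)$ memory. There are $O(h\log(1/\eps))$ rounds, and only
$(P,\alpha,\beta)$ passes from one to the next. Substituting
$W=O(h^4N\log(N/\eps))$ and $h=O(\log^2N)$ proves~(ii).

(iii) Run the algorithm on $(C/M,a/U,b/U)$ with $\eps=1/(2UM)$, and undo the
scaling. The gap is then at most $1/2$. A basic plan with integer marginals has
integer entries, as one sees by removing the leaves of its support forest.
Hence $\ip CP$ and the optimal value are integers, and $P$ is optimal.

For $\theta\in[0,1)$, put $\alpha_i^\theta=\lfloor\alpha_i+\theta\rfloor$ and
$\beta_j^\theta=-\lfloor\theta-\beta_j\rfloor$. This pair is dual feasible
because $C$ is integer. The average of its objective over $\theta$ is
$a^\top\alpha+b^\top\beta$. There are at most $N+1$ distinct pairs, and the best
one can be found with $O(N^2)$ operations. Its objective is an integer within
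$1/2$ of the optimal value, so it is optimal. The bounds in bits follow from
Proposition~\ref{prop:bits} below.
\end{proof}

\section{Efficient implementation}\label{sec:implementation}
\subsection{Implementation using passes through the lists}
The distributions $\pi_v$ together contain $N^2$ numbers at each level. Two
kinds of passes through a list give everything that the algorithm needs without
storing them.

A \emph{backward pass} computes $\pi_v$ for one vertex $v$. It starts with unit
mass at $v$ and reads the list from last to first. At a gate it mixes two
entries, and at a reset it sets one entry aside as stopped mass.

A \emph{forward pass} takes a function $f$ on $V$ and numbers $f_g$ on the
gates. It computes, for all $v$ at once,
\[
z_v=\sum_k\pi_v(k)f(k)+\sum_gp_v(g)f_g .
\]
It starts with $z=f$ and reads the list from first to last. At a reset of $v$,
it sets $z_v=f(v)$. At a gate $g$ between $u$ and $v$, it makes the update
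\[
(z_u,z_v)\leftarrow\big((1-\gamma)z_u+\gamma(z_v+f_g),\ (1-\gamma)z_v+\gamma(z_u+f_g)\big).
\]
Correctness follows by conditioning on the last item, as in
Lemma~\ref{lem:walks}. Either pass takes $O(N+|\cM_\lambda|)$ operations. By
Proposition~\ref{prop:size}, one pass through every nonempty list takes
$O(\Lambda N+W)=O(W)$ operations.

\begin{proposition}[Cost of a round]\label{prop:cost}
A round can be executed with $O(h^3W^2)$ operations and $O(W)$ memory.
\end{proposition}
\begin{proof}
We store the springs, the lists, the potential, the counters, and the numbers
$\Ent(\tilde\pi_u^\lambda)$. This takes $O(W)$ memory. When an item is
appended, at most two entropies change, and backward passes recompute them.

Forward passes with $f=0$ and $f_g=w_g$ give all ages. A forward pass with
$f=0$ and a single nonzero $f_g=1$ gives the numbers $p_v(g)$ for a report. For
a scan of $v$, compute $f=\log\tilde\pi_v$ at each level by a backward pass.
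Then
\[
D_H(\tilde\pi_u;\tilde\pi_v)=-\Ent(\tilde\pi_u)-\frac12\sum_k\pi_u(k)f(k)-\frac1{2N}\sum_kf(k),
\]
so one forward pass gives this distance for all $u$. Dijkstra's algorithm with
Fibonacci heaps~\cite{ft} executes~\ref{s:balance} with $O(W+N\log N)=O(W)$
operations.

Thus every iteration takes $O(W)$ operations, apart from the path searches in
an insertion and the final rounding. The path searches take $O(QW)$ operations
in each of at most $W$ insertions, and $Q=O(h^2)$. The rounding takes $O(WN)$
operations. Proposition~\ref{prop:length} completes the proof.
\end{proof}

\subsection{Finite precision}\label{sec:bits}
\begin{proposition}[Length of the numbers]\label{prop:bits}
For the scaled integer data in the proof of Theorem~\ref{thm:main}(iii), the
algorithm can be executed with numbers of $O(\log(NUM))$ bits.
\end{proposition}
\begin{proof}
Flows, labels and potentials are kept exactly. Let $\mu_0$ be the smallest
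parameter used. Each push and each insertion changes flows by integer multiples
of $\delta\mu$, and the rounding only adds and subtracts flows and marginals.
So all flows are multiples of $\delta\mu_0/U$. Displacements and labels are
multiples of $\delta2^{-\lfloor\Lambda\rfloor}$. Residual lengths and potentials
are therefore multiples of $\delta4^{-\lfloor\Lambda\rfloor}/M$. All these
denominators are polynomial in $NUM$.

Displacements and labels are polynomially bounded by~\eqref{eq:displacement}
and~\eqref{eq:mu}, and hence so are the flows. The algorithm keeps $\phi_o=0$,
so a hub spring at $v$ has slack $-\phi_v$. By
Proposition~\ref{prop:steps}(vi), a potential update leaves this slack in the
convex hull of its old value and the interval on which the spring is balanced.
Thus $|\phi_v|$ is at most $K(|\hat t_g|+2\delta)$ for some past or present
label of that spring, which is polynomially bounded.

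The remaining quantities are used only in tests. For a test, it suffices to
compare an approximation of error at most $1/40$ with $3/40$. A pass consists
of $O(W)$ convex combinations and additions, so rounding errors accumulate
additively. The logarithm is $2N$-Lipschitz on the range of the entries of
$\tilde\pi_v$, and each counter receives $O(h^3W)$ increments. Fixed-point
arithmetic with $O(\log(NUM))$ bits therefore gives the required accuracy. The
analysis uses only the two guarantees in the definition of a test, so it
applies unchanged.
\end{proof}

\section{Conclusions}\label{sec:conclusion}
Discrete OT with a general cost matrix can be solved deterministically, to any
accuracy, in nearly quadratic time and nearly linear memory. For square
problems, each cost entry is read only polylogarithmically many times on
average. Thus, up to logarithmic factors, an exact solution costs no more time
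or memory than one sweep of a scaling method.

We have not tried to reduce the constants or the powers of the logarithms, and
with the stated parameters the algorithm is not practical. It would be useful
to know how small the working set can be made. Two further questions remain:
whether the time can be lowered to $\tO(mn)$ when $m$ is much smaller than $n$,
and whether the scans can be grouped into few parallel sweeps.

\begin{thebibliography}{99}\small
\bibitem{awr} J.~Altschuler, J.~Weed and P.~Rigollet. Near-linear time
approximation algorithms for optimal transport via Sinkhorn iteration. In
\emph{NeurIPS}, 2017.
\bibitem{ajjst} S.~Assadi, A.~Jambulapati, Y.~Jin, A.~Sidford and K.~Tian.
Semi-streaming bipartite matching in fewer passes and optimal space. In
\emph{SODA}, 2022.
\bibitem{av} D.~S. Atkinson and P.~M. Vaidya. A cutting plane algorithm for
convex programming that uses analytic centers. \emph{Math. Program.}, 69, 1995.
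\bibitem{bblst} A.~Bernstein, J.~Blikstad, J.~Li, T.~Saranurak and T.-W. Tu.
Combinatorial maximum flow via weighted push-relabel on shortcut graphs. In
\emph{FOCS}, 2025.
\bibitem{bbst} A.~Bernstein, J.~Blikstad, T.~Saranurak and T.-W. Tu. Maximum
flow by augmenting paths in $n^{2+o(1)}$ time. In \emph{FOCS}, 2024.
\bibitem{blikstad} J.~Blikstad, J.~van den Brand, Y.~Efron, S.~Mukhopadhyay and
D.~Nanongkai. Nearly optimal communication and query complexity of bipartite
matching. In \emph{FOCS}, 2022.
\bibitem{vdb23} J.~van den Brand, L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng,
M.~Probst Gutenberg, S.~Sachdeva and A.~Sidford. A deterministic almost-linear
time algorithm for minimum-cost flow. In \emph{FOCS}, 2023.
\bibitem{vdb20} J.~van den Brand, Y.~T. Lee, D.~Nanongkai, R.~Peng,
T.~Saranurak, A.~Sidford, Z.~Song and D.~Wang. Bipartite matching in
nearly-linear time on moderately dense graphs. In \emph{FOCS}, 2020.
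\bibitem{chen22} L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg and
S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. In
\emph{FOCS}, 2022.
\bibitem{chin} S.~J.~K. Chin and M.~Schiffer. Annealed Sinkhorn with momentum:
Certified unregularized optimal transport in linear memory. arXiv:2609.33814,
2026.
\bibitem{ck} J.~Chuzhoy and S.~Khanna. Maximum bipartite matching in
$n^{2+o(1)}$ time via a combinatorial algorithm. In \emph{STOC}, 2024.
\bibitem{cuturi} M.~Cuturi. Sinkhorn distances: Lightspeed computation of
optimal transport. In \emph{NeurIPS}, 2013.
\bibitem{ft} M.~L. Fredman and R.~E. Tarjan. Fibonacci heaps and their uses in
improved network optimization algorithms. \emph{J. ACM}, 34, 1987.
\bibitem{fulkerson} D.~R. Fulkerson. An out-of-kilter method for minimal-cost
flow problems. \emph{J. SIAM}, 9, 1961.
\bibitem{gt} H.~N. Gabow and R.~E. Tarjan. Faster scaling algorithms for
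network problems. \emph{SIAM J. Comput.}, 18, 1989.
\bibitem{houtoh} D.~Hou and K.-C. Toh. A logarithmic-dual-update Bregman ADMM
for optimal transport. arXiv:2610.08087, 2026.
\bibitem{jst} A.~Jambulapati, A.~Sidford and K.~Tian. A direct
$\tO(1/\epsilon)$ iteration parallel algorithm for optimal transport. In
\emph{NeurIPS}, 2019.
\bibitem{kkov} R.~Khandekar, S.~Khot, L.~Orecchia and N.~K. Vishnoi. On a
cut-matching game for the sparsest cut problem. Technical report, UC Berkeley,
2007.
\bibitem{krv} R.~Khandekar, S.~Rao and U.~Vazirani. Graph partitioning using
single commodity flows. \emph{J. ACM}, 56, 2009.
\bibitem{lemley} H.~Lemley. When does BDRS converge? Counterexamples and
convergence theorems for matrix scaling and optimal transport.
arXiv:2612.15340, 2026.
\bibitem{mxz} S.~Ma, L.~Xiao and R.~Zhao. Bregman Douglas--Rachford splitting
method. arXiv:2509.08739, 2025.
\bibitem{schmitzer} B.~Schmitzer. A sparse multiscale algorithm for dense
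optimal transport. \emph{J. Math. Imaging Vis.}, 56, 2016.
\bibitem{wz} C.~Wallacher and U.~Zimmermann. A combinatorial interior point
method for network flow problems. \emph{Math. Program.}, 56, 1992.
\bibitem{ipot} Y.~Xie, X.~Wang, R.~Wang and H.~Zha. A fast proximal point
method for computing exact Wasserstein distance. In \emph{UAI}, 2019.
\bibitem{xuma} Y.~Xu and S.~Ma. GPU-accelerated Bregman Douglas--Rachford
splitting for discrete optimal transport. arXiv:2610.04715, 2026.
\end{thebibliography}

\appendix
\section{Support identification}\label{app:support}
Let $S$ be the union of the supports of all optimal plans. Hou and
Toh~\cite{houtoh} identify $S$ after finitely many BADMM iterations, without a
bound on their number. For integer data, a standard residual-graph argument
identifies $S$ within the bounds of Theorem~\ref{thm:main}(iii).

\begin{proposition}[Strict complementarity]
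Under the assumptions and within the bounds of Theorem~\ref{thm:main}(iii), one
can compute an optimal dual solution whose slack vanishes exactly on $S$.
\end{proposition}
\begin{proof}
Let $P$ and $(\alpha,\beta)$ be the integer optimal solutions, with slack $s$.
Form the digraph on $V$ with an arc $i\to j$ when $s_{ij}=0$ and an arc
$j\to i$ when $P_{ij}>0$. We claim that $(i,j)\in S$ if and only if $s_{ij}=0$
and $i,j$ lie in the same strongly connected component. If the latter holds,
sending a small amount around a cycle through $i\to j$ gives an optimal plan
that is positive at $(i,j)$; when the cycle has two arcs, $P$ is already such a
plan. Conversely, let $P'$ be optimal with $P'_{ij}>0$. Then $s_{ij}=0$. Either
$P_{ij}>0$, or $P'-P$ is a circulation in the digraph that uses $i\to j$. In
both cases this arc lies on a cycle.

Depth-first search finds the components with $O(N^2)$ operations and $O(N)$
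memory, reading the arcs from $C$ as needed. Number the components in
topological order, and let $\kappa_v\in\{1,\dots,N\}$ be the number of the
component of $v$. Replace $\alpha_i$ by $\alpha_i+\kappa_i/N$ and $\beta_j$ by
$\beta_j-\kappa_j/N$. The new slack is $s_{ij}+(\kappa_j-\kappa_i)/N$. It is
zero on $S$. Outside $S$ it is positive, because either $s_{ij}\ge1$, or
$s_{ij}=0$ and $\kappa_j>\kappa_i$. The new dual solution is feasible and
complementary to $P$, so it is optimal.
\end{proof}

\end{document}
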